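\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\begin{document}

\centerline{\bf Exact multifractal spectrum of the Lax matrix}
\medskip
\centerline{\bf of the Calogero system in thermal equilibrium}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf Abstract}
\medskip\noindent
{\em The bulk eigenvectors of the Lax matrix of the Calogero system with a
harmonic term are proved to be multifractal in the grand canonical ensemble.
At every coupling, the exponents of all moments of order $s>1/2$ are
obtained exactly from one integral equation.}

\bigskip\bigskip\noindent
We study $n$ particles on a line with the Hamiltonian
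\be\label{H}
H=\frac12\sum_{k}(p_k^2+q_k^2)+\sum_{k<l}(q_k-q_l)^{-2}=\frac12\tr(L^2+Q^2),
\ee
where
\be\label{L}
Q_{kl}=q_k\delta_{kl},\qquad
L_{kl}=p_k\delta_{kl}+i\,\frac{1-\delta_{kl}}{q_k-q_l}.
\ee

Perelomov [1], extending the method of Moser [2], showed that $L-iQ$ evolves
by unitary conjugation and multiplication by $e^{-it}$. The positions at
time $t$ are therefore the eigenvalues of $Q\cos t+L\sin t$. In particular,
the eigenvalues $\lambda_\alpha$ of $L$ are simple and are the positions
after a quarter of a period. The normalized eigenvectors $\psi_\alpha$
describe how a push given to one particle is shared among the others:
\[
|\psi_\alpha(k)|^2=\partial q_\alpha(\pi/2)/\partial p_k(0).
\]

Bogomolny, Giraud and Schmit [3] gave $(q,p)$ the Gibbs distribution and
found the law of the $\lambda_\alpha$. The resulting matrix has a random
diagonal and hopping that decays with the critical power $1/r$ [4], so it is
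a model of the Anderson transition. At such a transition one expects
$\sum_k|\psi_\alpha(k)|^{2s}\approx n^{-\tau(s)}$ with a nonlinear function
$\tau$, the multifractal spectrum [5]. For Lax matrices this function has been
studied numerically and in perturbation theory, with equally spaced $q_k$
[6], [7].\footnote{The review [5] describes the exact results of the physics
literature, such as the parabolic spectrum of Dirac fermions in a random
vector potential and isolated exponents of the spin quantum Hall transition.
Rigorous exponents for point-like scatterers are obtained in [8]. We know of
no earlier determination of the function $\tau(s)$ at finite coupling, even a
non-rigorous one, for a critical ensemble with $1/r$ hopping.}

Our purpose is to find $\tau(s)$ exactly. We use the grand canonical measure
\be\label{gibbs}
\Xi^{-1}\sum_{n\ge0}\frac{z^n}{n!}\,e^{-\eps H}\,d^nq\,d^np,
\qquad z>0\ \mbox{fixed},\quad \eps\to0,
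\ee
and write $\E$ for its mean. Here $n$ is of order $1/\eps$.\footnote{By [9],
$\int e^{-\eps H}d^nq\,d^np=(2\pi/\eps)^ne^{-\eps n(n-1)/2}$, so $\eps n$
tends in probability to the root of $\gamma e^\gamma=2\pi z$. This is not used in the proof. A
factor $g^2$ in front of the interaction is equivalent to replacing
$(z,\eps)$ by $(gz,g\eps)$, so $z$ plays the role of the coupling.}
Fix a point $(\xi,\eta)\in\mathbb{R}^2$ and put
$\zeta=ze^{-(\xi^2+\eta^2)/2}$.

Write $\mu=t+ib$. Let $S$ be the union of the real axis $S_1$ and the strip
$S_2=\{0<b<1/2\}$, and let $\sigma=1$ on $S_1$, $\sigma=2$ on $S_2$. Define
\be\label{G}
G(\mu,\mu')=\frac12\log\left|\Bigl(1+\frac1{(\mu-\mu')^2}\Bigr)
\Bigl(1+\frac1{(\mu-\bar\mu')^2}\Bigr)\right|,\qquad G_0(\mu)=G(\mu,0),
\ee
and $G\rho(\mu)=\int G(\mu,\mu')\rho(d\mu')$ for a measure $\rho$ on $S$. Put
\[
\nu=2\zeta\,dt\ \mbox{ on }S_1,\qquad
\nu=8\pi\zeta^2\,dt\,db\ \mbox{ on }S_2,\qquad
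\nu_s=e^{-(s-1)\sigma G_0}\nu .
\]
We shall prove the following statement.

\medskip\noindent
{\bf Theorem.} {\em For every $s>1/2$ the equations
\be\label{TBA}
\vt_s=e^{-\sigma G\vt_s}\,\nu_s,\qquad w_s=1-G(\sigma w_s\vt_s)
\ee
determine a unique positive measure $\vt_s$ and a unique bounded function
$w_s$. The integral
\be\label{tau}
\tau(s)=\int_S d(\vt_1-\vt_s)
\ee
converges. If $\Omega_\eps\subset\mathbb{R}^2$ are sets of positive area such
that $\sqrt\eps\,\Omega_\eps$ shrinks to $(\xi,\eta)$, then
\be\label{main}
\frac1{|\Omega_\eps|}\;\E\sum_{(q_k,\lambda_\alpha)\in\Omega_\eps}
|\psi_\alpha(k)|^{2s}=\eps^{\tau(s)+o(1)}.
\ee
The function $\tau$ is strictly concave, and $\tau'(s)=1-w_s(0)$ lies
strictly between $0$ and $1$.}
\medskip

Relation (\ref{main}) is the usual definition of $\tau$ in local form, which
is needed because the trapped gas is not homogeneous. At every coupling the
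dimensions $D_s=\tau(s)/(s-1)$ decrease strictly with $s$, so the
eigenvectors are multifractal. Since $\tau$ increases on a half-line, it is
never a parabola.\footnote{The range $s\le1/2$ is not treated here. The
symmetry proposed in [10] predicts $\tau(s)=2s-1+\tau(1-s)$ there.}

The proof expresses $|\psi_\alpha(k)|^2$ as a product over the eigenvalues of
$(Q-q_k)(L-\lambda_\alpha)$. These eigenvalues behave as a gas in a box of
length
\[
\ell=\log(1/\eps),
\]
and (\ref{TBA}) is its thermodynamic Bethe ansatz.\footnote{Equations of this
kind are derived for the repulsive Calogero fluid in [11], and for
sine-Gordon solitons and breathers in [12]. We use no result of these works.}
Below, $C$ and $c$ are positive constants independent of $\eps$.

\bigskip
We begin with the properties of $G$. It is symmetric, has a logarithmic
singularity on the diagonal, and decays as $|\mu-\mu'|^{-2}$. It is
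nonnegative, because $|\mu-\mu'|\le|\mu-\bar\mu'\pm i|$ when
$|b|,|b'|\le1/2$. Let $\nu^*$ stand for any real translate of $\nu_s$, or for
their limit $\nu$. It gives a disc of radius $r\le1$ mass at most $Cr^\kappa$,
where $\kappa=\min(1,2s-1)$. Hence the functions $G\rho$ with
$|\rho|\le C\nu^*$ are bounded and equicontinuous on $\bar S$.

For $b\ge b'$ an elementary integration gives
\be\label{four}
\int G(t+ib,ib')\,e^{-ikt}dt=\frac{2\pi}{|k|}\cosh kb'\,
\bigl(e^{-|k|b}-e^{-|k|}\cosh kb\bigr),
\ee
which equals $2\pi(1-b)$ at $k=0$. Consider a function
\[
\phi=G\rho-\delta G_0,\qquad |\rho|\le C\nu^*,\quad\delta\ge0 .
\]
Its even extension satisfies $-\Delta\phi=2\pi(\rho+\bar\rho)$ in $|b|<1/2$,
where $\bar\rho$ is the reflected measure, apart from a nonpositive atom at
$0$. We need three forms of the maximum principle.

\smallskip
(A) {\em The function $\phi$ cannot attain a positive global maximum on the
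line $b=1/2$.}

At $b=1/2$ the logarithmic derivative of (\ref{four}) in $b$ is
$-2|k|-k\coth(k/2)$, whatever $b'$ is. Therefore, on this line,
\be\label{bc}
\partial_b\phi+2\phi+\mbox{p.v.}\int\bigl(\phi(t)-\phi(t+r)\bigr)
\Bigl(\frac2{\pi r^2}+\frac\pi{\sinh^2\pi r}\Bigr)dr=0 .
\ee
This holds for each $G(\cdot,\mu')$, and so for $\phi$ in the sense of
distributions. Near the line $\rho$ has a bounded density, so $\phi$ has
H\"older continuous first derivatives and (\ref{bc}) holds pointwise. At a
positive maximum its left side would be positive.

\smallskip
(B) {\em If $M\ge0$ and $\rho\le0$ on the set $\{\phi>M\}$, then $\phi\le M$.}

Suppose $\sup\phi>M$. After translating along a maximizing sequence and
passing to a limit, we may assume that the supremum is attained. Near an
interior point of maximum $\phi$ is subharmonic, so such a point forces
$\phi$ to be constant. In every case (A) is contradicted.

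\smallskip
(C) {\em If $w=1-G\rho$ and $0\le\rho\le Cw_+\nu^*$, then $w>0$ on $\bar S$.}

By (B) we have $w\ge0$, and by (A) $w$ has no zero on $b=1/2$. Suppose
$w(\mu_0)=0$ at an interior point. In the disc of small radius $r$ about
$\mu_0$, let $h\ge w$ be the harmonic function with the boundary values of
$w$. Green's formula and Harnack's inequality give
\[
0=w(\mu_0)\ge h(\mu_0)-C\int\log\frac r{|\mu-\mu_0|}\,h\,d(\nu^*+\bar\nu^*)
\ge(1-Cr^\kappa)\,h(\mu_0).
\]
Thus $w=0$ in the disc. The zero set is then the whole strip, which is
impossible.
\smallskip

Now let $\vt_s$ and $\vt_{s+\delta}$ solve (\ref{TBA}), and put
$\phi=G(\vt_s-\vt_{s+\delta})-\delta G_0$. Then
$\vt_{s+\delta}=e^{\sigma\phi}\vt_s$. For $\delta\ge0$, (B) gives $\phi\le0$,
and hence $\vt_{s+\delta}\le\vt_s$ and $|\phi|\le\delta G_0$. The case
$\delta=0$ proves the uniqueness of $\vt_s$. The uniqueness of $w_s$ follows
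by applying (B) to the difference of two solutions. Integrating $\phi\le0$
over the line $b=1/2$ and using (\ref{four}), we find
$\int d(\vt_s-\vt_{s+\delta})\le\delta$. So (\ref{tau}) converges.

The existence of a solution, with $w_s>0$, will come from the Gibbs measure.
Granting it, integrate $1=w_s+G(\sigma w_s\vt_s)$ against
$\vt_s-\vt_{s+\delta}$. For $\delta\ne0$ of either sign this gives
\[
\tau(s+\delta)-\tau(s)=\delta\,(1-w_s(0))
-\int(e^{\sigma\phi}-1-\sigma\phi)\,w_s\,d\vt_s .
\]
The last integral is positive and is $O(\delta^2)$. This proves the last
sentence of the theorem.

\bigskip
Next we introduce coordinates adapted to the base point
$(q^\circ,p^\circ)=(\xi,\eta)/\sqrt\eps$. Put $X=Q-q^\circ$, $Y=L-p^\circ$,
$A=XY$ and $v=(1,\ldots,1)^T$. Then (\ref{L}) gives the relation of [13],
\be\label{comm}
A-A^+=[X,Y]=i(vv^+-1).
\ee
Call a phase point regular if the eigenvalues $\mu_j$ of $A$ are distinct and
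no two of them differ by $i$. Regularity is the nonvanishing of an analytic function
on each chamber. It holds for large momenta in general position, and so it
holds almost everywhere.\footnote{In the variables $\log|q_k-q^\circ|$ the
matrix $A$ is similar to the Lax matrix of two kinds of particles with
potentials $\sinh^{-2}$ and $-\cosh^{-2}$. The coordinates that follow are
essentially Ruijsenaars' action-angle variables for that system [14], the
complex $\mu_j$ being its bound states. We derive what is needed.}

Since $A^+=YX$ has the same spectrum as $A$, we may write
$\bar\mu_j=\mu_{j^*}$. Let $Ae_j=\mu_je_j$. By (\ref{comm}),
$(1+2\,{\rm Im}\,\mu_j)|e_j|^2=|v^+e_j|^2$. At a regular point it follows
that $|{\rm Im}\,\mu_j|<1/2$ and that we may normalize $v^+e_j=1$. In the
same way choose $f_j$ with $A^+f_j=\mu_jf_j$ and $v^+f_j=1$. Then
(\ref{comm}) becomes
\be\label{gram}
e_{k^*}^+e_j=\frac1{1-i(\mu_j-\mu_k)},\qquad
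f_{k^*}^+f_j=\frac1{1+i(\mu_j-\mu_k)}.
\ee
The relations $AX=XA^+$ and $A^+Y=YA$ imply
\be\label{XY}
\sqrt\eps\,X=\sum_jx_j\,e_je_{j^*}^+,\qquad
\sqrt\eps\,Y=\sum_jy_j\,f_jf_{j^*}^+,
\ee
with $x_{j^*}=\bar x_j$ and $y_{j^*}=\bar y_j$. For $P(\mu)=\det(\mu-A)$,
(\ref{comm}) gives
\be\label{P}
P(\mu+i)/P(\mu)=1+i\,v^+(\mu-A)^{-1}v .
\ee
We have $f_{k^*}^+e_j=0$ for $k\ne j$, and the residues of (\ref{P}) show that
$1/(f_{j^*}^+e_j)=\prod_{k\ne j}(1+i/(\mu_j-\mu_k))$. So $XY=A$ is equivalent to
\be\label{xy}
x_jy_j=\eps\mu_jV_j,\qquad V_j=\prod_{k\ne j}\bigl(1+(\mu_j-\mu_k)^{-2}\bigr).
\ee

Conversely, take any set of triples $(\mu_j,x_j,y_j)$ that is closed under
conjugation, has distinct $\mu_j$ with $|{\rm Im}\,\mu_j|<1/2$, and satisfies
(\ref{xy}). On the span of
\be\label{model}
e_j(u)=e^{(i\mu_j-1/2)u}\in L^2(0,\infty)
\ee
define $Ae_j=\mu_je_j$ and $v^+e_j=1$. Then $A-A^+=i(vv^+-1)$, and (\ref{XY})
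defines Hermitian $X,Y$ with $XY=A$. In an eigenbasis of $X$ with suitable
phases, (\ref{comm}) forces the form (\ref{L}). Hence such sets correspond
bijectively to unordered regular phase points.

To find the volume element, conjugate $X,Y$ by $g=(e_1,\ldots,e_n)$. Since
$v^+dg=0$, this changes $\tr(Y\,dX)$ only by $i\,d\log\det g$. The matrix $X$
becomes ${\rm diag}(x)K$, where $K$ depends on the $\mu_j$ alone, and $XY$
becomes ${\rm diag}(\mu)$. Therefore $\sum dp_k\wedge dq_k$ differs from
$\sum d\mu_j\wedge d\log x_j$ by a form in the $\mu_j$ alone, and
\be\label{vol}
d^nq\,d^np=\Bigl|\prod_j d\mu_j\wedge d\log x_j\Bigr| .
\ee

We call the eigenvalues lying in $S$ {\em points}. Let $d^\times x$ be the
Haar measure on $\mathbb{R}^*$ or $\mathbb{C}^*$ that projects to $d\log|x|$.
In (\ref{vol}) a real point contributes $2\,dt\,d^\times x$, and a conjugate
pair contributes $8\pi\,dt\,db\,d^\times x$. So (\ref{gibbs}) becomes
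\be\label{gas}
\Xi^{-1}e^{-\En(x,y)}\sum_{N\ge0}\frac1{N!}\prod_{j=1}^N\nu(d\mu_j)\,d^\times x_j ,
\ee
where $y$ is given by (\ref{xy}) and, with sums over the whole spectrum,
\[
\En=\frac12\|x\|_2^2+\xi\sum x_j+\frac12\|y\|_2^2+\eta\sum y_j,\qquad
\|x\|_2^2=\sum_{j,k}\frac{x_jx_k}{1+(\mu_j-\mu_k)^2}.
\]
Here $\|x\|_2$ is the Hilbert--Schmidt norm of $\sum x_je_je_{j^*}^+$ in the
model (\ref{model}). We denote its operator norm by $\|x\|_\infty$. Its trace
norm is at most $\|x\|_1=\sum|x_j|(1-4b_j^2)^{-1/2}$. By (\ref{gram}),
$\|x\|_\infty=\sqrt\eps\|X\|$ and $\|y\|_\infty=\sqrt\eps\|Y\|$.

\bigskip
The eigenvectors of $L$ have a simple form in these coordinates. Suppose
$(q^\circ,p^\circ)=(q_k,\lambda_\alpha)$. Regularity still holds almost
everywhere: for large momenta, with $p_k$ the $\alpha$-th in order, the
eigenvalues of $A$ are $(q_l-q_k)(p_l-p_k)+O(1)$. Now $A$ has an eigenvalue
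$\mu_0=0$, and $x_0=y_0=0$. The kernels of $X$ and $Y$ are spanned by the unit
vectors $f_0$ and $e_0$. Hence
\be\label{key}
|\psi_\alpha(k)|^2=|f_0^+e_0|^2=\frac1{V_0}
=\prod_{j\ne0}\frac{\mu_j^2}{1+\mu_j^2}.
\ee

Near such a phase point use $(x_0,y_0)$ as coordinates in place of
$(\mu_0,x_0)$. To first order, $q_k-q^\circ=x_0/(\sqrt\eps V_0)$ and
$\lambda_\alpha-p^\circ=y_0/(\sqrt\eps V_0)$. By (\ref{xy}), at $x_0=y_0=0$,
\[
d\mu_0\,dx_0/|x_0|=dx_0\,dy_0/(\eps V_0)=V_0\,dq_k\,d\lambda_\alpha .
\]
The remaining points form a configuration in which each $V_j$ has the extra
factor $1+\mu_j^{-2}$. We absorb this factor in $x_j$, which preserves
$d^\times x_j$. Thus the left side of (\ref{main}) is the average, over base
points in $\Omega_\eps$, of
\be\label{palm}
M_s=\zeta\;\E\Bigl[e^{-(s-1)U(0)}\,e^{\En(x,y)-\En(\tilde x,y)}\Bigr],
\qquad\tilde x_j=(1+\mu_j^{-2})x_j,
\ee
where $U(\mu)=\sum\sigma_jG(\mu,\mu_j)$, the sum being over points.

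It is enough to prove $M_s=\eps^{\tau(s)+o(1)}$ along every sequence
$\eps\to0$ on which $(\xi,\eta)$ converges. We fix such a sequence. Put
$Z(s)=\E\,e^{-(s-1)U(0)}$, and let $\E_s$ denote the mean with the additional
weight $e^{-(s-1)U(0)}/Z(s)$. This replaces $\nu$ by $\nu_s$ in (\ref{gas}).

Two rough bounds are easiest in the original variables. By (\ref{P}),
$0\le U(0)\le2\log(1+n\|X^{-1}\|\|Y^{-1}\|)$. Given $n$ and the relative
variables, the mean position and mean momentum are independent Gaussian
variables of variance $1/(\eps n)$, and they shift the spectra of $X$ and $Y$.
Since the interaction is repulsive, the correlation functions are bounded by
those of the ideal gas, so $\E\,n^k\le C_k\eps^{-k}$. As $2-2s<1$, these facts
give the upper bound in
\be\label{rough}
\eps^{C}\le Z(s)\le\eps^{-C}\qquad(s>1/2).
\ee
The lower bound follows from the convexity of $\log Z$ and $Z(1)=1$.

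The same comparison with the ideal gas shows that $\sqrt\eps\|Q\|>\ell/2$ has
probability at most $e^{-c\ell^2}$. By [1] and the invariance of the Gibbs
measure, $\|L\|$ has the same law as $\|Q\|$. H\"older's inequality and
(\ref{rough}) now show that, under $\E_s$ too,
\be\label{norm}
\|x\|_\infty\le\ell,\qquad\|y\|_\infty\le\ell
\ee
with probability tending to one. From here on all probabilities refer to
$\E_s$.

\bigskip
The finer estimates rest on a way of deleting eigenvalues two at a time. A
{\em block} is either a point $t+id\in S_2$, or two real points $t\pm d$ with
$d\le d_0$, where $d_0$ is a small absolute constant. We may take $t=0$,
because $\|x\|_2$ is invariant under real translations of the spectrum.

To delete a block, multiply the other $x_j$ and $y_j$ by $m(\mu_j)$ and
$\tilde m(\mu_j)$. For a complex block take $m=m_d$ and $\tilde m=m_{-d}$,
and for a real block take $m=\tilde m=\hat m$, where
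\[
m_b=\frac{\mu^2+b^2}{\mu^2+(1-b)^2},\qquad
\hat m=\frac{\mu^2-d^2}{\sqrt{(1+(\mu-d)^2)(1+(\mu+d)^2)}}.
\]
The product $m\tilde m$ cancels the factor of the block in $V_j$. So a
configuration $\omega$ goes to a configuration $\omega'$ that again satisfies
(\ref{xy}), and the measures $d^\times x_j$ are preserved. We claim that for
each of these multipliers and for arbitrary $x$ with $x_{j^*}=\bar x_j$,
\be\label{contr}
\|x\|_2^2-\|mx\|_2^2\ge c\,\Bigl|\sum_j(1-m(\mu_j))x_j\Bigr|^2 .
\ee

Indeed, $\|x\|_2$ is the norm of $F(u)=\sum x_je^{i\mu_ju}$ in
$L^2(\mathbb{R},\frac12e^{-|u|}du)$. In this space integration by parts gives
\be\label{parts}
2\,{\rm Re}\langle f,f'\sgn u\rangle=\|f\|^2-|f(0)|^2,\qquad
-\langle h,f''\rangle=\langle h'-h\sgn u,f'\rangle .
\ee
For $|b|<1/2$ let $f=\sum x_je^{i\mu_ju}/(\mu_j^2+(1-b)^2)$. Then $x$ and
$m_bx$ correspond to $(1-b)^2f-f''$ and $b^2f-f''$, and (\ref{parts}) yields
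\be\label{def}
\|x\|_2^2-\|m_bx\|_2^2=2(1-2b)\|f'-bf\sgn u\|^2+(1-2b)^2|f(0)|^2 .
\ee
Since $\sum(1-m_b(\mu_j))x_j=(1-2b)f(0)$, this proves (\ref{contr}) for $m_b$.

For the real block put $T=1/(1+\mu^2)$. Then
\[
\hat m=\frac{1-(1+d^2)T}{\sqrt{1-2d^2T+d^2(4+d^2)T^2}}=m_0+d^2T^2h_d(T),
\]
where $h_d$ is analytic and uniformly bounded in $|T|\le3$ for small $d$. On
$F$ the multiplier $T$ acts as convolution with $\frac12e^{-|u|}$. This
operator has norm at most $2$ and commutes with differentiation. With $f=TF$,
the sequence $\hat mx$ therefore corresponds to $-f''+d^2h$, where
$\|h\|+\|h'\|\le C(\|f\|+\|f'\|)$. Let $\mathcal D=2\|f'\|^2+|f(0)|^2$ be the
right side of (\ref{def}) at $b=0$. By (\ref{parts}),
$\|f\|^2\le C\mathcal D$, and so
\[
\|x\|_2^2-\|\hat mx\|_2^2\ge(1-Cd^2)\mathcal D,\qquad
|f(0)-d^2h(0)|^2\le C\mathcal D .
\]
This proves (\ref{contr}) for $\hat m$.

By (\ref{contr}), the part of $\En(\omega)-\En(\omega')$ that depends on $x$
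is at least $-C$ for all $x$. The multipliers vanish on the block $B$. As a
function of the block coordinates $x_B$, this part is therefore a quadratic
polynomial with leading term $\frac12\|x_B\|_2^2\ge cd^2\sum_B|x_j|^2$. The
same holds for $y$. Completing the squares, we obtain
\[
\En(\omega)\ge\En(\omega')-C+\sum_{j\in B}\Gamma_j,\qquad
\Gamma_j=cd^2\bigl(|x_j-x_j^\circ|^2+|y_j-y_j^\circ|^2\bigr),
\]
where $x_j^\circ,y_j^\circ$ depend only on $\omega'$ and $\mu_B$. Hence, for
every $\Psi\ge0$,
\be\label{del}
\E_s\sum_B\Psi(\omega',\mu_B,x_B)\le C\,\E_s\int\Psi(\omega,\mu_B,x_B)
\prod_{j\in B}e^{-\Gamma_j}\nu_s(d\mu_j)\,d^\times x_j .
\ee

The length available to $\log|x_j|$ is $W_j=-\log|x_jy_j|$. By (\ref{xy}),
\be\label{W}
W_j=\ell-\sum_{k\ne j}\sigma_kG(\mu_j,\mu_k)-\log|\mu_j|
-\log\bigl((2b_j)^{-2}-1\bigr),
\ee
where the last term is absent for real points. Separating the regions
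$|x_j|>1/d$ and $|y_j|>1/d$, we find, for any $x_j^\circ,y_j^\circ$ and any
$0<\gamma<1$,
\be\label{int}
\int e^{-\Gamma_j}d^\times x_j\le(W_j)_++C\log\frac1d,\qquad
\int|x_j|^\gamma e^{-\Gamma_j}d^\times x_j\le C_\gamma d^{-\gamma}.
\ee
Call a point {\em free} if $|x_j|,|y_j|\le e^{-\sqrt\ell}$. If the first
integral is restricted to points that are not free, $(W_j)_+$ may be replaced
by $2\sqrt\ell$.

Since $G\ge0$, we have $W_j\le\ell+\log_+(1/|\mu_j|)-\log(1-2b_j)$. Apply
(\ref{del}) to complex points, and to pairs of real points in an interval of
length $d_0$. It shows that {\em over any unit interval of $t$ the mean number
of points is at most $C\ell$, and the mean number of those that are not free
is at most $C\sqrt\ell$.}

\bigskip
We can now describe the configurations that matter. There are constants
$C_1,C_2$ such that, with $R=\ell^{C_1}$ and $\Delta=\ell^{-C_2}$, the
following conditions hold with probability tending to one. A configuration
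that satisfies them will be called {\em typical}. A point is {\em near} if
$|t_j|\le R$ and {\em far} otherwise.

\begin{description}
\item[I.] The bounds (\ref{norm}) hold, and
\[
\sum_{\rm far}|\mu_j|^{-2}\le1,\qquad
\sum_{\rm far}|\mu_j|^{-2}|x_j|(1-4b_j^2)^{-1/2}\le\ell^{-2}.
\]
\item[II.] In $|t|\le3R$ the eigenvalues are at distance at least $\Delta$
from one another and from the lines $b=\pm1/2$.
\item[III.] Divide $S_1$ into intervals and $S_2$ into squares, of side
$h\asymp\ell^{-1/4}$. For each such cell $I$ meeting $|t|\le2R$ and each
$\theta\in[1/\log\ell,2]$, the number of points in $I$ with
$W_j\le\theta\ell$ is at most $C\theta\ell\,\nu_s(I)+C\log^2\ell$.
\end{description}

To prove I, put $a_j=(1+|\mu_j|)^{-7/4}|x_j|(1-4b_j^2)^{-1/2}$. First consider
the points that belong to some block. By (\ref{del}) and (\ref{int}), the
mean of $\sum a_j^{2/3}$ over those with $|\mu_j|\ge1$ is at most $C\ell$. So
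is the mean of $\sum a_j^{\kappa/2}$ over those with $|\mu_j|<1$. Their sum
$\sum a_j$ is thus at most $\ell^C$ with probability tending to one.

The remaining points are real and are more than $2d_0$ apart. Let $\mu_k$ be
one of them. Testing the operator $\sum x_je_je_{j^*}^+$ on the function
$u^{N-1}e_k(u)/(N-1)!$ gives
\[
\Bigl|\sum_jx_j\bigl(1+(\mu_j-\mu_k)^2\bigr)^{-N}\Bigr|\le C_N\|x\|_\infty .
\]
Isolate the term $x_k$, multiply by $(1+|\mu_k|)^{-7/4}$, and sum over these
$k$. For a large fixed $N$, their separation gives
\[
{\sum}'a_k\le C\ell+\tfrac12{\sum}'a_k+C{\sum}''a_j ,
\]
where $\sum''$ is over the points in blocks and $\sum'$ is over the others.
Hence the sum of all $a_j$ is at most $\ell^C$. The second sum in I is then at
most $CR^{-1/4}\ell^C$, and the first has mean at most $C\ell/R$. A large
$C_1$ gives I.

A violation of II involves one block or two complex points. One or two
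applications of (\ref{del}) bound its probability by
$CR\ell^2\Delta^{\kappa/2}$. We choose $C_2$ so that this tends to zero.

For III, let $N$ be the number in question and let
$k=2\lceil\log^2\ell\rceil$. Delete $k$ of these points, one block after
another. Under II each deletion raises the other $W_j$ by $O(\log\ell)$, and
$\log(1/d)=O(\log\ell)$. So at every step the first bound in (\ref{int}) is at
most $2\theta\ell$. Iterating (\ref{del}), we get
\[
\E_s\bigl[N(N-1)\cdots(N-k+1);\ {\rm II}\bigr]\le\bigl(C\theta\ell\,\nu_s(I)\bigr)^k .
\]
The probability that II holds and $N\ge2C\theta\ell\,\nu_s(I)+k$ is thus at
most $2^{-k}$. It remains to sum over the polynomially many cells and the
dyadic values of $\theta$.

\medskip
Let $U^*(\mu)$ be the sum $U(\mu)$ without the points at distance less than
$\Delta$ from $\mu$. We show that for small $\eps$ all typical configurations
satisfy
\be\label{room}
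U^*(\mu)\le(1-c)\ell\quad(|t|\le R),\qquad W_j\ge c\ell\quad
\mbox{for all near points}.
\ee

By II and (\ref{W}), $W_j=\ell-U^*(\mu_j)+O(\log\ell)$ for the points of the cells in III.
The only possible exception is the point closest to $0$, whose $W_j$ may be
larger. In particular, III with $\theta=2$ counts all points but one.

Take any sequence of typical configurations with $\eps\to0$, and translate
each by a real number of modulus at most $R$. Along a subsequence the
translates of
\[
\rho_\eps=\ell^{-1}\sum_j\sigma_j\delta_{\mu_j}
\]
converge vaguely to a measure $\rho\le C\nu^*$. By I and III, the
contributions to $U^*(\mu)/\ell$ of points that are close to $\mu$ or distant
from it are bounded as follows:
\be\label{tails}
\begin{array}{ll}
\mbox{distance below }h:& C(h^\kappa+\ell^{-1}\log^2\ell)\log\ell=o(1),\\[2pt]
\mbox{distance between }h\mbox{ and }r<1/2:& Cr^\kappa\log(1/r)+o(1),\\[2pt]
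\mbox{distance above }1/r:& Cr+o(1).
\end{array}
\ee
So $U^*/\ell\to G\rho$ locally uniformly on $\bar S$. Put $w=1-G\rho$.
Condition III, applied on the sets $\{w<\theta\}$, gives $\rho\le Cw_+\nu^*$.
By (C), $w>0$ on $\bar S$. Since the sequence and the translations were
arbitrary, (\ref{room}) follows.

\bigskip
Equations (\ref{TBA}) are now obtained by inserting one free point. Suppose
that all near points have $W_j>2\sqrt\ell$. A near point that is not free then
has exactly one coordinate, $x_j$ or $y_j$, of modulus greater than
$e^{-\sqrt\ell}$. Define the {\em record} $\varrho$ of a configuration to
consist of all the $\mu_j$, these large coordinates with their labels, and
the $y_j$ of the far points.

The map $x\mapsto{\rm const}/x$ preserves $d^\times x$. Integrating
(\ref{gas}) over the coordinates of the free near points, we see that
$\varrho$ has the density
\[
p(\varrho)={\rm const}\cdot\langle e^{-\En}\rangle
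\prod_{\rm free,\ near}(W_j-2\sqrt\ell).
\]
The brackets denote the average over those coordinates. The reference measure
is again a sum of product measures, and each free near point enters it only
through $\nu_s(d\mu_j)$.

Let $f$ be continuous, with compact support in $S_1\setminus\{0\}$ or in
$S_2$. Let $\varrho+\mu$ be the record $\varrho$ with a free point added at
$\mu\in{\rm supp}\,f$. Call the pair $(\varrho,\mu)$ {\em admissible} if
$\mu$ is at distance at least $\Delta$ from the points of $\varrho$, and at
least one of $\varrho$, $\varrho+\mu$ is the record of a typical
configuration.

For an admissible pair the insertion lowers each $W_j$ by
$\sigma(\mu)G(\mu,\mu_j)=O(\log\ell)$. By (\ref{room}), all near points of
both records have $W_j\ge c\ell$. The recorded coordinates do not change. The
unrecorded coordinates of near points are at most $e^{-\sqrt\ell}$ before and
after, and the far $x_j$ are multiplied by $1+O(|\mu_j|^{-2})$. By I--III, $x$
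and $y$ change by $O(\ell^{-2})$ in the norm $\|\cdot\|_1$. By (\ref{norm}),
$\En$ then changes by $O(1/\ell)$. Thus, uniformly,
\be\label{ratio}
\frac{p(\varrho+\mu)}{p(\varrho)}=(1+o(1))\bigl(\ell-U(\mu)\bigr)
\prod_{\rm free,\ near}
\Bigl(1-\frac{\sigma(\mu)G(\mu,\mu_j)}{W_j-2\sqrt\ell}\Bigr).
\ee
For $\Psi$ supported on admissible pairs, the definition of a density gives
the insertion identity familiar from [15],
\be\label{gnz}
\E_s\sum_{\rm free}\Psi(\varrho-\mu_j,\mu_j)
=\E_s\int\Psi(\varrho,\mu)\,\frac{p(\varrho+\mu)}{p(\varrho)}\,\nu_s(d\mu).
\ee

The random measures $\rho_\eps$ are tight. Let $\rho$ be a limit in law along
a subsequence. As shown above, almost surely $w=1-G\rho$ is positive and
$\vt=\rho/(\sigma w)\le C\nu_s$. In (\ref{gnz}) take
$\Psi=\ell^{-1}\sigma(\mu)f(\mu)\Phi(\rho_\eps)$ on admissible pairs, where $\Phi$ is
a bounded Lipschitz function of finitely many integrals of compactly
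supported continuous functions.

Both expressions under $\E_s$ in (\ref{gnz}) are bounded, by III and
(\ref{ratio}). So configurations that are not typical contribute $o(1)$. For
typical ones, every term on the left is admissible, and the excluded values
of $\mu$ on the right have measure $O(\ell\Delta^\kappa)=o(1)$.

Only $o(\ell)$ points in a bounded region fail to be free, with probability
tending to one. Also $W_j/\ell$ approaches $w(\mu_j)$, apart from at most one
point, and each factor of the product in (\ref{ratio}) is $1-o(1)$. By
(\ref{room}) and (\ref{tails}), this product therefore tends to
$e^{-\sigma G\vt(\mu)}$. The limit of (\ref{gnz}) is
\[
\E\Bigl[\Phi(\rho)\int f\,d\rho\Bigr]
=\E\Bigl[\Phi(\rho)\int f\,\sigma w\,e^{-\sigma G\vt}\,d\nu_s\Bigr].
\]
Since $\Phi$ and $f$ are arbitrary, $(\vt,w)$ solves (\ref{TBA}) almost
surely. This proves the existence of a solution with $w_s>0$. By uniqueness,
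$\rho_\eps\to\sigma w_s\vt_s$ in probability.

\medskip
It remains to evaluate (\ref{palm}). The limit measure has a positive density
on $S_1\setminus\{0\}$. So, with probability tending to one, every point within
$\Delta$ of $0$ belongs to a block. By (\ref{del}) the mean number of such
blocks tends to zero. We may thus assume that there is no point within
$\Delta$ of $0$, and then
\[
U(0)/\ell=U^*(0)/\ell\to1-w_s(0)=\tau'(s)\quad\mbox{in probability}.
\]
By (\ref{rough}), $\E_se^{\delta U(0)}\le e^{C\ell}$ for small $\delta>0$, so
the means converge as well. Now $(\log Z)'(s)=-\E_sU(0)$ is monotone in $s$.
Integration from $1$ to $s$ gives
\be\label{Z}
Z(s)=\eps^{\tau(s)+o(1)}.
\ee

In (\ref{palm}) we have $x=m_0\tilde x$, so (\ref{contr}) gives
$M_s\le CZ(s)$. For the opposite bound, observe that $M_s/\zeta$ is the total mass
of (\ref{gas}) with $\nu$ replaced by $\nu_s$ and each $V_j$ multiplied by
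$1+\mu_j^{-2}$. This lowers $W_j$ by $G_0(\mu_j)$. On typical records with no
point within $\Delta$ of $0$, the argument that led to (\ref{ratio}) shows
that the density is multiplied by
\[
(1+o(1))\prod_{\rm free,\ near}\Bigl(1-\frac{G_0(\mu_j)}{W_j-2\sqrt\ell}\Bigr).
\]
By (\ref{room}) this is at least $c$. Hence $M_s\ge cZ(s)$. Together with
(\ref{Z}), this completes the proof of the theorem.

\bigskip
We end with some explicit values. Define $a\in(0,1)$ by
\[
2\pi\zeta=\frac a{1-a}\exp\frac a{1-a}.
\]
At $s=1$ the solution does not depend on $t$, and by (\ref{four}) the kernel
reduces to $2\pi(1-\max(b,b'))$. Substitution in (\ref{TBA}) shows that
\[
\vt_1=\frac a\pi\,dt\ \mbox{ on }S_1,\qquad
\vt_1=\frac{2a^2\,dt\,db}{\pi(1-2ab)^2}\ \mbox{ on }S_2,\qquad
w_1=\frac{(1-a)^2}{1-2ab}.
\]
So $D_1=\tau'(1)=1-(1-a)^2$. This is the expression conjectured in [7] for the
related Ruijsenaars--Schneider ensemble. As $\zeta$ runs from $0$ to $\infty$
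it takes every value between $0$ and $1$.

For small $a$ we may iterate the identity
\[
\vt_1-\vt_s=\bigl(1-e^{-(s-1)\sigma G_0+\sigma G(\vt_1-\vt_s)}\bigr)\vt_1 ,
\]
gaining a factor $O(a)$ in total variation at each step. The first step gives
\[
D_s=\frac{a}{\pi(s-1)}\int\bigl(1-(1+t^{-2})^{1-s}\bigr)dt+O(a^2)
=\frac{2a\,\Gamma(s-\frac12)}{\sqrt\pi\,\Gamma(s)}+O(a^2),
\]
which has the form found by perturbation theory in [6], [7]. For $s=2$ the
second step requires the integrals
\[
\iint\frac{t^2\,G(t,t')\,dt\,dt'}{(1+t^2)(1+t'^2)}=2\pi^2\Bigl(1-\log\frac32\Bigr),
\qquad
\int_{S_2}(1-e^{-2G_0})\,dt\,db=\pi-\frac\pi4\log3 .
\]
They enter with the coefficients $-a^2/\pi^2$ and $2a^2/\pi$, and so
\be
D_2=a+\frac{a^2}2\log\frac{27}{16}+O(a^3).
\ee
The approximate rule $D_2\approx D_1/(2-D_1)$ of [16] would give
$a+a^2/2+O(a^3)$, so it is not an identity for this ensemble.

\bigskip
\begin{thebibliography}{99}
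\bibitem{1} A. M. Perelomov, Completely integrable classical systems connected
with semi-simple Lie algebras. II, Preprint ITEP--27, Moscow, 1976.
\bibitem{2} J. Moser, Adv. Math. {\bf 16} (1975) 197.
\bibitem{3} E. Bogomolny, O. Giraud and C. Schmit, Phys. Rev. Lett. {\bf 103}
(2009) 054103; Integrable random matrix ensembles, arXiv:1104.3777.
\bibitem{4} L. S. Levitov, Phys. Rev. Lett. {\bf 64} (1990) 547.
\bibitem{5} F. Evers and A. D. Mirlin, Rev. Mod. Phys. {\bf 80} (2008) 1355.
\bibitem{6} E. Bogomolny and O. Giraud, arXiv:1106.5898 and arXiv:1112.2164.
\bibitem{7} E. Bogomolny and O. Giraud, Eigenfunction entropy and spectral
compressibility for critical random matrix ensembles, arXiv:1011.3686.
\bibitem{8} J. P. Keating and H. Uebersch\"ar, Multifractal scaling of quantum
eigenfunctions in the thermodynamic limit, arXiv:2611.08087.
\bibitem{9} G. Gallavotti and C. Marchioro, J. Math. Anal. Appl. {\bf 44}
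(1973) 661; J.-P. Fran\c{c}oise, Commun. Math. Phys. {\bf 117} (1988) 37.
\bibitem{10} A. D. Mirlin, Y. V. Fyodorov, A. Mildenberger and F. Evers,
Phys. Rev. Lett. {\bf 97} (2006) 046803.
\bibitem{11} H. Spohn, Hydrodynamic scales of integrable many-particle
systems, arXiv:2301.08504, Chapter 11.
\bibitem{12} R. Koch and A. Bastianello, Exact thermodynamics and transport in
the classical sine-Gordon model, arXiv:2303.16932.
\bibitem{13} D. Kazhdan, B. Kostant and S. Sternberg, Comm. Pure Appl. Math.
{\bf 31} (1978) 481.
\bibitem{14} S. N. M. Ruijsenaars, Publ. Res. Inst. Math. Sci. {\bf 30}
(1994) 865.
\bibitem{15} X. X. Nguyen and H. Zessin, Math. Nachr. {\bf 88} (1979) 105.
\bibitem{16} J. A. M\'endez-Berm\'udez, A. Alc\'azar-L\'opez and I. Varga,
Europhys. Lett. {\bf 98} (2012) 37006.
\end{thebibliography}

\end{document}
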